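\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\emph{Proof.}\ }{\hfill$\dashv$\par\medskip}

\newcommand{\Oof}{\mathcal{O}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\first}{\operatorname{first}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\WR}{\operatorname{WReach}}
\newcommand{\Dst}{\textsc{Dst}}
\newcommand{\Dsf}{\textsc{Dsf}}

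\title{Algorithmic Properties of Digraphs with Sparse Directed Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Kreutzer and Tazari proposed directed minors as the basis of a sparsity theory
for digraphs. Kreutzer, Ossona de Mendez, Rabinovich and Siebertz showed that
forbidding dense directed minors of bounded depth makes local problems
tractable. We show that forbidding dense directed minors of arbitrary depth
does the same for global ones. Let $d\geq 1$ bound the arc density of the
directed minors of an $n$-vertex digraph. This parameter is bounded on planar
and on $H$-minor-free digraphs, but also on classes whose underlying graphs
exclude no minor and have no small separators.

We construct reachability labels of $\Oof(d^2\log^8 n)$ bits, and labels of
similar length for $(1+\varepsilon)$-approximate distances. Conversely, on a
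class closed under subgraphs, a directed minor of density $d$ forces labels of
$d/4$ bits. Hence such a class has reachability labels of polylogarithmic length
\emph{if and only if} its directed minors have polylogarithmic density.

We also prove that the flow relaxations of directed Steiner tree with $k$
terminals and of directed Steiner forest have integrality gaps
$\Oof(d^2\log^3k)$ and $\Oof(d^6\log^{18}n)$, with deterministic
polynomial-time rounding. The proofs use no separators. They rest on a crossing
inequality for directed paths and on a version of the weak coloring numbers in
which paths take the place of vertices.
\end{abstract}

\section{Introduction}

In undirected graphs, the density of minors governs a great deal of algorithmic
behavior. If the minors of bounded depth are sparse, the class has
\emph{bounded expansion}, and local problems become easy~\cite{sparsity}. If all
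minors are sparse, the class excludes a minor, and there are also good
algorithms for global problems such as distance labeling and network design.

For digraphs one would like a theory of the same reach that takes the
directions of the arcs into account. Its existence has been
doubted~\cite{ganian}. Kreutzer and Tazari~\cite{kt} introduced \emph{directed
minors} and \emph{directed bounded expansion}, and Kreutzer, Ossona de Mendez,
Rabinovich and Siebertz~\cite{kors}, building on~\cite{krsw}, showed that the
local half of the undirected theory largely survives for these notions. They
asked for digraph parameters whose range of applications compares with that of
the undirected ones.

For the global half, the strongest tool has been Thorup's
theorem~\cite{thorup} that a planar digraph can be recursively separated by a
few directed paths. It underlies the known results on labeling~\cite{thorup},
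Steiner problems~\cite{fm,cjkzz,cj} and cuts~\cite{ks} in planar digraphs. Its
hypothesis, however, concerns the underlying undirected graph. Directed bounded
expansion cannot serve as a substitute. Subdividing all arcs sufficiently often
moves any digraph into a class of bounded expansion, and changes neither
reachability nor the cost of a Steiner tree.

In this paper we show that the density of \emph{all} directed minors, denoted
$\nabla_\infty(G)$, can serve as a substitute, and that for reachability
labeling it is exactly the right one. Classes with bounded $\nabla_\infty$ occur
in~\cite[Corollary~3.3]{kors}, which gives a parameterized algorithm for Steiner
trees. They include all classes whose underlying graphs exclude a minor. They
also include classes whose underlying graphs contain subdivided cliques and
expanders, so that separators, $r$-divisions and embeddings are unavailable. In
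the rest of the introduction, $d=\max\{1,\nabla_\infty(G)\}$ and $n=|V(G)|$.

Our basic tool is a crossing inequality (Theorem~\ref{thm:cross}). Suppose that
a $\gamma$-fraction of all pairs of vertices are joined by given directed paths.
Then two random ones among these paths meet with probability
$\Omega(\gamma/d^2)$. The statement is a directed relative of the crossing
lemma~\cite{acns,leighton} and of the bounds on intersecting flows in minor-free
graphs due to Biswal, Lee and Rao~\cite{blr} and Kelner, Lee, Price and
Teng~\cite{klpt}. Like these, it is proved by sampling. The additional
difficulty is that the branch sets have to be out-trees and in-trees.

Our first application is \textsc{Directed Steiner Tree} (\Dst), where a root has
to be connected to $k$ terminals at minimum cost. In general digraphs,
polylogarithmic approximations are known only in quasi-polynomial
time~\cite{charikar,gll}, and the flow relaxation has integrality gap
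$\Omega(\sqrt k)$~\cite{zk} and $n^{\Omega(1)}$~\cite{ll}. For planar digraphs,
Friggstad and Mousavi~\cite{fm} gave an $\Oof(\log k)$-approximation, and
Chekuri et al.~\cite{cjkzz} bounded the gap by $\Oof(\log^2k)$. For minor-free
digraphs there is a constant-factor approximation when no two non-terminals are
adjacent~\cite{fmquasi}. We prove that a greedy algorithm rounds the relaxation
within a factor $\Oof(d^2\log^3k)$ on every digraph (Theorem~\ref{thm:dst}).
Thus a polynomial integrality gap can only be caused by a directed minor of
polynomial density.

Next we prove a structure theorem (Theorem~\ref{thm:hubs}). Given any
polynomial-size family of directed paths, the vertex set can be partitioned into
a sequence of directed paths, called \emph{hubs}, such that an average vertex
weakly reaches only $\Oof(d^2\log^6n)$ hubs along the family. Weak reachability
is meant as in the generalized coloring numbers. The hubs play the role of
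Thorup's separator paths, although they need not separate anything.

We use the hubs to construct \emph{reachability labels}, that is, bit strings
attached to the vertices such that the labels of $u$ and $v$ alone determine
whether $u$ reaches $v$. General digraphs need about $n/4$ bits per
vertex~\cite{begs}, and planar digraphs need only polylogarithmically
many~\cite{thorup}. For minor-free digraphs, the published bounds known to us
are labels of roughly $\sqrt n$ bits obtained from separators, and oracles of
subquadratic size~\cite{lw,kz}. We obtain labels of $\Oof(d^2\log^8n)$ bits, and
labels of similar length for approximate distances (Theorem~\ref{thm:labels}).
This leads to our main result (Theorem~\ref{thm:char}). On every class closed
under subgraphs, the optimal label length and the density of directed minors
agree up to a square and polylogarithmic factors. In particular, we determine
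which of these classes have labels of polylogarithmic length.

The last application is \textsc{Directed Steiner Forest} (\Dsf), where $k$
ordered pairs have to be connected. In general it is hard to approximate within
$2^{\log^{1-\varepsilon}n}$~\cite{dk}. Chekuri and Jain~\cite{cj} gave an
$\Oof(\log^6k)$-approximation for planar digraphs and asked whether the
integrality gap is polylogarithmic there. We bound the gap by
$\Oof(d^6\log^{18}n)$ on every digraph (Theorem~\ref{thm:dsf}).

All our algorithms are deterministic, and none needs to know $d$. We have not
optimized the logarithmic factors, and on planar digraphs the specialized
algorithms give better labels and ratios. We leave open whether the label length
can be made nearly linear in $d$, and whether the flow-cut theorem of~\cite{ks}
also extends to sparse directed minors.

\section{Directed minors and their density}

Digraphs are finite, have no loops or parallel arcs, and have $n\geq2$ vertices.
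All paths are directed and simple, and a single vertex is a path. Two paths
\emph{meet} if they have a common vertex. For a function $w$ and a set $S$ we
write $w(S)=\sum_{s\in S}w(s)$. Logarithms are to base $2$, and numbers in the
input of an algorithm are rational.

\smallskip\noindent\textbf{Directed minors.}
We use the definition of~\cite{kt}. A \emph{model} of $H$ in $G$ consists of
disjoint subgraphs $\delta(v)\subseteq G$ for $v\in V(H)$, and of an arc of $G$
from $\delta(u)$ to $\delta(v)$ for each $(u,v)\in E(H)$. The heads and tails of
these arcs are the \emph{entries} and \emph{exits} of the subgraphs containing
them. Inside each $\delta(v)$, every entry must reach every exit, some
\emph{source} vertex must reach all exits, and some \emph{sink} vertex must be
reached from all entries. If a model exists, $H$ is a \emph{directed minor} of
$G$. It has \emph{depth $r$} if the required paths can be chosen with at most
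$r$ arcs. Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over the directed
minors of depth $r$, and let $\nabla_\infty(G)=\max_r\nabla_r(G)$. These
parameters do not change when all arcs are reversed.

\smallskip\noindent\textbf{Split models.}
Only one kind of model will be needed. A \emph{split model} is a family of
disjoint vertex sets $X_1,\dots,X_p,Y_1,\dots,Y_q$, each with a distinguished
\emph{root}. The root of $X_i$ must reach every vertex of $X_i$ inside $G[X_i]$,
and every vertex of $Y_j$ must reach the root of $Y_j$ inside $G[Y_j]$. The
model has \emph{depth $r$} if paths with at most $r$ arcs suffice for this. A
pair $(i,j)$ is \emph{linked} if some arc leads from $X_i$ to $Y_j$.

\begin{lemma}\label{lem:split}
A split model of depth $r$ has at most $\nabla_r(G)(p+q)$ linked pairs.
Conversely, $G$ has a split model with at least $\nabla_\infty(G)(p+q)/4$ linked
pairs.
\end{lemma}
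\begin{proof}
The linked pairs form a directed minor of depth $r$ on $p+q$ vertices. For the
converse, take a densest directed minor $H$. By a random choice, there is a
partition $(A,B)$ of $V(H)$ with at least $|E(H)|/4$ arcs from $A$ to $B$. For
$a\in A$, let $X_a$ consist of the vertices that the source of $\delta(a)$
reaches in $\delta(a)$. For $b\in B$, let $Y_b$ consist of the vertices that
reach the sink of $\delta(b)$ in $\delta(b)$.
\end{proof}

The sets of a split model are connected in the underlying graph. Hence, if that
graph has no $K_h$-minor, then $\nabla_\infty(G)=\Oof(h\sqrt{\log h})$ by the
theorem of Kostochka and Thomason~\cite{kostochka,thomason}. No converse holds.

\begin{example}
Let $G$ arise from $G_0$ by adding any number of sinks of in-degree at most $g$
and sources of out-degree at most $g$, attached to arbitrary vertices of $G_0$,
where $g\geq 1$. Then $\nabla_\infty(G)\leq4g(\nabla_\infty(G_0)+1)$. Indeed, a
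new vertex contributes to the linked pairs of a split model only if it is a
root. Deleting such roots removes at most $g(p+q)$ links and breaks each set
into at most $g$ sets of the same kind. Now apply Lemma~\ref{lem:split}. Already
for edgeless $G_0$ and $g=2$, we obtain an orientation of the $1$-subdivision of
every graph.
\end{example}

\section{Crossings of directed paths}

Let $\mu$ assign non-negative weights to the paths of $G$. We write $|\mu|$ for
the total weight and define
\[\crs(\mu)=\sum_{(P,P')\colon P\text{ meets }P'}\mu(P)\mu(P'),\]
where the sum is over ordered pairs and includes $P=P'$. Throughout the paper,
$C=20000$.

\begin{theorem}\label{thm:cross}
Let $r\in\mathbb N\cup\{\infty\}$ and $d\geq\max\{1,\nabla_r(G)\}$. Let $\alpha$
and $\beta$ be probability distributions on $V(G)$. Suppose that $\mu$ is
supported on paths with at most $r$ arcs, and that for all $a,b\in V(G)$ the
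paths from $a$ to $b$ have total weight at most $\alpha(a)\beta(b)$. Then
\[\crs(\mu)\geq\frac{|\mu|^3}{Cd^2}.\]
\end{theorem}

We will sample start and end vertices together with paths between them. If
crossings are rare, then most sampled paths with different starts and different
ends are disjoint. Paths with a common start or a common end may still meet in
any order, so we cannot simply cut each path into an initial and a final part.
We therefore build the sets $Y_j$ from additional paths with independent start
vertices.

\begin{proof}
Let $\gamma=|\mu|$. Then $\gamma\leq1$, and we may assume $\gamma>0$. Put
$\theta=2\crs(\mu)/\gamma$ and $N=\lfloor16d/\gamma\rfloor+1\leq17d/\gamma$. It
suffices to prove $\theta>1/(32N^2)$, since then
$\crs(\mu)>\gamma/(64N^2)\geq\gamma^3/(Cd^2)$. Suppose that
$\theta\leq1/(32N^2)$.

Call a path \emph{crowded} if the paths meeting it have total weight more than
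$\theta$. By Markov's inequality, the crowded paths have total weight at most
$\gamma/2$. Let $\mu'$ be obtained by setting their weights to $0$, so that
$|\mu'|\geq\gamma/2$.

We fill a table with $4N$ rows and $N$ columns. The cells in the first $N$ rows
are \emph{main} cells, and the others are \emph{auxiliary}. Choose independently
a vertex $b_j\sim\beta$ for every column $j$, a vertex $a_i\sim\alpha$ for every
row $i\leq N$, and a vertex $a_{ij}\sim\alpha$ for every auxiliary cell $(i,j)$.
For a main cell put $a_{ij}=a_i$. Given these vertices, fill the cells
independently: cell $(i,j)$ receives each path $P$ from $a_{ij}$ to $b_j$ with
probability $\mu'(P)/(\alpha(a_{ij})\beta(b_j))$, and stays empty with the
remaining probability. Overall, each cell contains a given path $P$ with
probability $\mu'(P)$.

Two cells are \emph{unrelated} if they lie in different columns and are not main
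cells of the same row. The contents of two unrelated cells are independent. A
path in an auxiliary cell is \emph{clean} if it meets no path in an auxiliary
cell of another column.

Let $\sigma$ be a main cell of column $j$ that contains a path $P_\sigma$.
Suppose that column $j$ has another non-empty cell. Let $z_\sigma$ be the first
vertex of $P_\sigma$ that lies on the path of another cell of column $j$. It
exists because all these paths end in $b_j$. Among the other cells of column $j$
whose paths contain $z_\sigma$, choose one uniformly at random and call it the
\emph{partner} of $\sigma$. A non-empty main cell $\sigma$ is \emph{promising}
if none of the following happens.
\begin{enumerate}
\item[(1)] $P_\sigma$ meets the path of a cell unrelated to $\sigma$.
\item[(2)] The partner of $\sigma$ exists and is a main cell.
\item[(3)] The partner of $\sigma$ exists, is auxiliary, and its path is not
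clean.
\end{enumerate}

\begin{claim}\label{cl:prom}
Every main cell is promising with probability at least $\gamma/4$.
\end{claim}
\begin{claimproof}
Condition on $\sigma$ containing a given path, which is not crowded. By the
union bound, (1) has probability at most $4N^2\theta$. Under our conditioning,
which fixes $b_j$, the contents of the other $4N-1$ cells of column $j$ are
independent and identically distributed. So each of them is equally likely to be
the partner, and (2) has probability at most $(N-1)/(4N-1)\leq1/4$. For (3),
condition further on all of column $j$ and on the choice of the partner. The
auxiliary cells of the other columns are independent of this information, and
the path of the partner is not crowded. So (3) has probability at most
$4N^2\theta$. The three bounds add up to at most $1/2$, and $\sigma$ is
non-empty with probability $|\mu'|\geq\gamma/2$.
\end{claimproof}

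By Claim~\ref{cl:prom} we can fix an outcome with at least $N^2\gamma/4>4dN$
promising cells. At most one of them in each column has no partner. Moreover, at
most one promising cell $\sigma$ in each row $i$ has $z_\sigma=a_i$. Indeed, in
that case $a_i$ lies on an auxiliary path in the column of $\sigma$, so (1)
holds for every other non-empty cell of row $i$. Discard the cells of these two
kinds, and call the remaining promising cells \emph{good}. There are more than
$4dN-2N\geq2dN$ good cells.

Let $Y_j$ be the set of vertices on the clean auxiliary paths of column $j$. For
$i\leq N$, let $X_i$ be the set of vertices that lie strictly before $z_\sigma$
on $P_\sigma$ for some good cell $\sigma$ of row $i$. The sets $Y_j$ are
disjoint, by the definition of clean. The part of a good path $P_\sigma$ before
$z_\sigma$ avoids the paths of all other cells of its column, by the choice of
$z_\sigma$. It avoids the paths of all unrelated cells, because (1) fails. Hence
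$X_i$ is disjoint from every $Y_j$ and from every other $X_{i'}$.

The non-empty sets among these form a split model of depth $r$, with roots $a_i$
and $b_j$. For each good cell $\sigma=(i,j)$, the arc of $P_\sigma$ entering
$z_\sigma$ leads from $X_i$ to $Y_j$. So the model has at most $2N$ sets and
more than $2dN$ linked pairs, contradicting Lemma~\ref{lem:split}.
\end{proof}

The exponent of $d$ cannot be lowered. Consider the butterfly network with $m$
inputs, and give weight $1/m^2$ to each of its $m^2$ paths from an input to an
output. Every vertex lies on $m$ of them, so $|\mu|=1$ and
$\crs(\mu)\leq(\log m+1)/m$. A directed minor of density $d$ has at least $d^2$
arcs, so the theorem applies with $d^2=2m\log m$.

\section{Steiner trees}

\begin{definition}
An instance of \Dsf{} consists of a digraph $G$, costs $c_e\geq0$ on its arcs,
and $k\geq2$ distinct pairs $(s_i,t_i)$ of vertices. We seek a cheapest arc set
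that contains a path from $s_i$ to $t_i$ for every $i$. \Dst{} is the case in
which all $s_i$ are equal. The \emph{flow relaxation} minimizes
$c(x)=\sum_ec_ex_e$ over all $x\geq0$ that, as arc capacities, admit a unit flow
from $s_i$ to $t_i$ for each $i$ separately.
\end{definition}

Vertex costs in \Dst, as used in~\cite{kors}, can be moved to the entering arcs
without changing the digraph. We say that a probability distribution $\varphi$
on paths \emph{fits into} $x$ if a random path from $\varphi$ uses each arc $e$
with probability at most $x_e$. Its expected cost is then at most $c(x)$. By
flow decomposition, we can compute in polynomial time an optimal $x$ and, for
every $i$, a distribution $\varphi_i$ on polynomially many paths from $s_i$ to
$t_i$ that fits into $x$.

We prove the rounding statement for an ordered list of roots, because
Section~\ref{sec:forest} needs this form. Given distinct \emph{roots}
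$u_1,\dots,u_q$, the \emph{rank} of a path starting in $u_j$ is $j$.

\begin{lemma}\label{lem:round}
Let $d=\max\{1,\nabla_\infty(G)\}$, and let $t_1,\dots,t_k$ be vertices, not
necessarily distinct. For each $i$, let $\varphi_i$ be an explicitly given
distribution on paths from the roots to $t_i$ that fits into $x$, and let
$\rho_i$ be the least rank in its support. In polynomial time we can compute an
arc set of cost $\Oof(d^2\log^3(2k))\cdot c(x)$ in which every $t_i$ is
reachable from a root $u_j$ with $j\geq\rho_i$.
\end{lemma}
\begin{proof}
Let $z=c(x)$ and $L=\lceil\log(8k)\rceil$. If $z=0$, all paths in the supports
are free, so assume $z>0$. We show how to serve three quarters of the indices
$i$ at cost $\Oof(d^2L^2z)$. Repeating this $\Oof(\log(2k))$ times on the
remaining indices proves the lemma.

We grow an arc set $F$, initially empty. A vertex is \emph{$j$-supplied} if it
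is reachable in $F$ from a root of index at least $j$. The \emph{live part} of a
path $Q$ of rank $j$ is the subpath from its last $j$-supplied vertex to its
end, and $\ell(Q)$ is the cost of the live part. To \emph{buy} $Q$ means to add
its live part to $F$. Afterwards all vertices of that part are $j$-supplied.
Live parts only shrink as $F$ grows.

An \emph{item} is a pair $(i,Q)$ with $Q$ in the support of $\varphi_i$. Its
weight is $\varphi_i(Q)$, so the total weight is $k$. First discard the items
whose paths cost more than $8z$. Their weight is at most $k/8$. Then run $L$
stages, with $D=8z,4z,2z,\dots$ in turn. At the start of stage $D$, all
remaining items satisfy $\ell(Q)\leq D$. A remaining item is \emph{active} as
long as $\ell(Q)>D/2$. Let
\[\gamma=\frac1{kz}\sum_{(i,Q)\text{ active}}\varphi_i(Q)\,\ell(Q).\]
While the active items have total weight more than $k/(8L)$, buy the path of an
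active item, chosen to decrease $\gamma$ as much as possible. Then discard the
items that are still active. Every purchase makes an item inactive, so the
running time is polynomial.

\begin{claim}\label{cl:drop}
Every purchase decreases $\gamma$ by at least $\gamma^2/(2Cd^2)$.
\end{claim}
\begin{claimproof}
Consider the triples $(i,Q,e)$ in which $(i,Q)$ is active and $e$ is an arc of
the live part of $Q$. Give such a triple the weight $\varphi_i(Q)c_e/(kz)$, so
that the total weight is $\gamma$. The \emph{trace} of the triple is the subpath
of $Q$ from the head of $e$ to $t_i$. Let $\mu(P)$ be the total weight of the
triples with trace $P$, and put
\[\alpha(v)=\frac1z\sum_{e\text{ enters }v}c_ex_e,\qquad
\beta(v)=\frac{|\{i:t_i=v\}|}k.\]
Since every $\varphi_i$ fits into $x$, the hypothesis of Theorem~\ref{thm:cross}
holds, and $\crs(\mu)\geq\gamma^3/(Cd^2)$.

Suppose that the traces of $(i,Q,e)$ and $(i',Q',e')$ meet, and that the rank of
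$Q$ is at least the rank $j'$ of $Q'$. Buying $Q$ makes the common vertex
$j'$-supplied. Then $e'$ leaves the live part of $Q'$, and the triple
$(i',Q',e')$ disappears. By symmetry, ordered pairs with this order of ranks
account for at least half of $\crs(\mu)$. So if we draw a triple in proportion
to its weight and buy its path, the expected weight of the disappearing triples
is at least $\crs(\mu)/(2\gamma)$. No new triples appear.
\end{claimproof}

By Claim~\ref{cl:drop}, every purchase raises $1/\gamma$ by at least
$1/(2Cd^2)$. Before each purchase of stage $D$ we have $\gamma>D/(16Lz)$. Hence
the stage makes at most $1+32Cd^2Lz/D$ purchases, each of cost at most $D$.
Together, the $L$ stages cost $\Oof(d^2L^2z)$.

The discarded items have total weight at most $k/4$. So at least $3k/4$ indices
keep an item, and each of these items has $\ell(Q)\leq8z/2^L\leq z/k$. Buying
one of them for each such index costs at most $z$ in total, and serves these
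indices.
\end{proof}

With a single root we obtain the following.

\begin{theorem}\label{thm:dst}
There is a deterministic polynomial-time algorithm which, given a feasible
instance of \Dst{} on a digraph $G$, returns a solution of cost at most
$\Oof(d^2\log^3k)$ times the optimum of the flow relaxation, where
$d=\max\{1,\nabla_\infty(G)\}$.
\end{theorem}

As $d\leq n$, the instances of~\cite{ll} with gap $n^{\Omega(1)}$ show that a
polynomial dependence on $d$ is necessary.

\section{Generalized coloring numbers of path systems}

The weak coloring numbers are defined by ordering the vertices and charging
every short path to its smallest vertex. This cannot work for long paths, even
in a grid. We order a partition into paths instead, in the spirit of the
decompositions of undirected minor-free graphs in~\cite{heuvel}.

\begin{definition}
A \emph{path system} in $G$ is a set $\QQQ$ of paths that is closed under taking
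subpaths and contains all single vertices. A \emph{hub order} is a sequence
$\HHH$ of disjoint paths, the \emph{hubs}, that cover $V(G)$. For $Q\in\QQQ$,
let $\first(Q)$ be the earliest hub that meets $Q$. The set of hubs
\emph{weakly reachable} from a vertex $v$ is
\[\WR[\QQQ,\HHH,v]=\{\first(Q): Q\in\QQQ,\ v\in V(Q)\}.\]
We write $\WR[v]$ when $\QQQ$ and $\HHH$ are clear.
\end{definition}

From now on, $\lambda=\lfloor\log(2n)\rfloor+1$ and $J=2\lambda$.

\begin{theorem}\label{thm:hubs}
Let $\QQQ$ be a path system in $G$ whose members have at most $r$ arcs, let
$d=\max\{1,\nabla_{Jr}(G)\}$, and let $w\colon V(G)\to\mathbb R_{\geq0}$. In
time polynomial in $|\QQQ|$ and the size of $G$ and $w$, we can compute a hub
order $\HHH$ such that every hub is a concatenation of at most $J$ members of
$\QQQ$ and
\[\sum_{v\in V(G)}w(v)\,\bigl|\WR[\QQQ,\HHH,v]\bigr|\;\leq\;
\Oof\bigl(d^2\log^5n\cdot\log|\QQQ|\bigr)\cdot w(V(G)).\]
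\end{theorem}

The crossing inequality provides a path that meets many others. The difficulty
is that such a path might be weakly reachable from far too many vertices. We
control this by passing to concatenations of members of $\QQQ$, until one more
member no longer adds many reachable pairs.

\begin{proof}
We may assume that $w$ is not identically zero. Replacing $w(v)$ by
$1+n\,w(v)/w(V(G))$ loses a factor of at most $2$. So assume that $w\geq1$ and
that $W=w(V(G))=2n<2^\lambda$. Put $\Lambda=\log|\QQQ|\geq1$. The \emph{cost} of
a hub $H$ is the weight of the set $\{v:H\in\WR[v]\}$. We have to bound the
total cost of the hubs.

We choose the hubs one by one. A member of $\QQQ$ is \emph{alive} if it avoids
all hubs chosen so far. Write $a\to_jb$ if some walk from $a$ to $b$ is a
concatenation of at least one and at most $j$ alive members. Such a walk can be
taken to be a path. Indeed, cutting out a closed subwalk only drops members or
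replaces them by subpaths. Define
\[\Phi_j=\sum_{(a,b)\colon a\to_jb}w(a)w(b),\qquad
\Psi=\sum_{j=1}^J\ln(1+\Phi_j).\]
These quantities never increase, and initially $\Psi=\Oof(\lambda^2)$. As long
as some vertex is not covered by the hubs, we run a \emph{phase}.

\smallskip\noindent\textbf{Setting up a phase.}
All quantities in this paragraph refer to the start of the phase. We have
$1\leq\Phi_1\leq\dots\leq\Phi_{J+1}\leq W^2<2^J$. Hence we can choose $j\leq J$
with $\Phi_{j+1}\leq2\Phi_j$. For an uncovered vertex $v$, let
\[\mathrm{out}(v)=w(\{b:v\to_{j+1}b\}),\qquad
\mathrm{in}(v)=w(\{a:a\to_{j+1}v\}).\]
For $0\leq p,q<\lambda$, let $A_p$ be the set of uncovered vertices with
$2^p\leq\mathrm{out}(v)<2^{p+1}$, and let $B_q$ be the set of those with
$2^q\leq\mathrm{in}(v)<2^{q+1}$. Put
\[M_{pq}=\sum_{a\in A_p,\ b\in B_q,\ a\to_jb}w(a)w(b),\qquad
K_{pq}=(2^{p+1}+2^{q+1})\,w(A_p)\,w(B_q).\]
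Then $\sum M_{pq}=\Phi_j$ and $\sum K_{pq}\leq4W\Phi_{j+1}\leq8W\Phi_j$. Choose
$(p,q)$ with $M_{pq}>0$ so as to maximize $M_{pq}^2/K_{pq}$, and write $A,B,M,K$
for $A_p,B_q,M_{pq},K_{pq}$. By the Cauchy--Schwarz inequality,
\[\Phi_j\leq\frac M{\sqrt K}\sum_{p',q'}\sqrt{K_{p'q'}}
\leq\frac M{\sqrt K}\,\lambda\sqrt{8W\Phi_j},\]
and therefore
\begin{equation}\label{eq:class}
\frac KM\leq8\lambda^2W\cdot\frac M{\Phi_j}.
\end{equation}

\noindent\textbf{Running a phase.}
A pair $(a,b)\in A\times B$ has weight $w(a)w(b)$. It is \emph{open} if
$a\to_jb$ currently holds. We perform steps $t=1,2,\dots$ as long as the open
pairs have total weight at least $M/2$.

In step $t$, fix for every open pair $(a,b)$ a path that witnesses $a\to_jb$,
and give it the weight $w(a)w(b)/(w(A)w(B))$. Call this weight function $\mu_t$.
With $\gamma=M/(w(A)w(B))$ we have $\gamma/2\leq|\mu_t|\leq\gamma$. For
$Q\in\QQQ$, let $\pi_t(Q)$ be the probability that a path drawn from
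$\mu_t/|\mu_t|$ meets $Q$. As the next hub, choose a path in the support of
$\mu_t$ that minimizes
\[S_t=\sum_{Q\text{ alive after step }t}\ \prod_{s\leq t}(1+\pi_s(Q)).\]
Every step covers a new vertex, so all phases together have at most $n$ steps.
Each step takes polynomial time.

\begin{claim}\label{cl:steps}
The number $m$ of steps in the phase is at most $24Cd^2J\Lambda/\gamma$.
\end{claim}
\begin{claimproof}
Let $S_0\leq|\QQQ|$ be the number of members alive at the start of the phase. If
the hub of step $t$ were drawn from $\mu_t/|\mu_t|$, then the term of each alive
$Q$ would be multiplied by $(1+\pi_t(Q))(1-\pi_t(Q))\leq1$ in expectation. Hence
$S_t\leq S_{t-1}\leq|\QQQ|$. As $1+y\geq2^y$ for $y\in[0,1]$, every $Q$ that is
alive before step $\tau$ satisfies
\[\sum_{t<\tau}\pi_t(Q)\leq\Lambda.\]
A path $P$ in the support of $\mu_\tau$ consists of at most $J$ such members. So
the $\mu_t$-weights of the paths meeting $P$, summed over all $t<\tau$, are at
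most $\gamma J\Lambda$.

Now let $\mu=\frac1m\sum_{t=1}^m\mu_t$. Separating pairs of paths from the same
step and from different steps, we get
\[\crs(\mu)\leq\frac{m\gamma^2+2m\gamma^2J\Lambda}{m^2}
\leq\frac{3J\Lambda\gamma^2}m.\]
On the other hand, $\mu$ is supported on paths with at most $Jr$ arcs. It
satisfies the hypothesis of Theorem~\ref{thm:cross}, with $\alpha$ and $\beta$
proportional to $w$ on $A$ and on $B$, respectively. So
$\crs(\mu)\geq(\gamma/2)^3/(Cd^2)$, and the claim follows.
\end{claimproof}

\begin{claim}\label{cl:cost}
Every hub chosen in the phase costs at most $2^{p+1}+2^{q+1}$.
\end{claim}
\begin{claimproof}
Let $H$ be such a hub, running from $a\in A$ to $b\in B$. Suppose that
$H=\first(Q)$ and that $v$ lies on $Q$. Then $Q$ was alive at the start of the
phase, and so were the at most $j$ members that form $H$. If $Q$ meets $H$ at or
after $v$, we can follow $Q$ and then $H$, so $v\to_{j+1}b$ held at the start of
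the phase. Otherwise $Q$ meets $H$ before $v$, and $a\to_{j+1}v$ held. Thus the
cost of $H$ is at most $\mathrm{in}(b)+\mathrm{out}(a)$.
\end{claimproof}

By Claims~\ref{cl:steps} and~\ref{cl:cost} and by~\eqref{eq:class}, the hubs of
the phase cost at most
\[24Cd^2J\Lambda\cdot\frac KM\;\leq\;192\,Cd^2J\Lambda\lambda^2W\cdot
\frac M{\Phi_j},\]
where $\Phi_j\geq1$ is the value at the start of the phase. During the phase,
$\Phi_j$ decreases by at least $M/2$. So $\Psi$ decreases by at least
$(M/2)/(1+\Phi_j)\geq M/(4\Phi_j)$. Summing over all phases, and using that
$\Psi$ starts at $\Oof(\lambda^2)$ and stays non-negative, we obtain a total
cost of $\Oof(d^2\Lambda\lambda^5)\cdot W$.
\end{proof}

The theorem also says something about the ordinary weak coloring numbers of
digraphs, for which the bounds in~\cite{krsw} are exponential in $r$. For a
linear order $L$ of $V(G)$, let $\WR_r[G,L,v]$ be the set of vertices $u$ that
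are smallest on some path with at most $r$ arcs from $u$ to $v$ or from $v$ to
$u$.

\begin{corollary}
Let $r\geq1$ and $d=\max\{1,\nabla_{Jr}(G)\}$. For every weighting of $V(G)$
there is a linear order $L$ for which the weighted average of $|\WR_r[G,L,v]|$
is $\Oof(d^2r^2\log^7n)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:hubs} to the system of all paths with at most $r$ arcs,
for which $\log|\QQQ|=\Oof(r\log n)$. List the vertices hub by hub. Every vertex
of $\WR_r[G,L,v]$ lies on a hub in $\WR[v]$, and a hub has at most $Jr+1$
vertices.
\end{proof}

\section{Reachability and distance labels}

\begin{definition}
A class $\CCC$ of digraphs has \emph{reachability labels of length $\ell(n)$} if
for every $n$ there is a decoding function with the following property. The
vertices of every $n$-vertex digraph in $\CCC$ can be labeled with strings of
$\ell(n)$ bits such that, given the labels of $u$ and $v$, the function decides
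whether $u$ reaches $v$. For \emph{$(1+\varepsilon)$-distance labels}, the arcs
have lengths in $\{1,\dots,\Delta\}$, and the function must return a value
between $\dist(u,v)$ and $(1+\varepsilon)\dist(u,v)$. This value is $\infty$ if
$u$ does not reach $v$.
\end{definition}

\subsection{Constructing labels}

We first turn the average bound of Theorem~\ref{thm:hubs} into a bound for every
vertex. The result is a $2$-hop cover in the sense of Cohen et
al.~\cite{chkz}, with paths as hubs. In this subsection,
$d=\max\{1,\nabla_\infty(G)\}$.

\begin{lemma}\label{lem:cover}
Let $\mathcal P$ be a set of at most $n^2$ paths, and let $\QQQ$ be the smallest
path system containing it. In polynomial time we can compute $\Oof(\log n)$ hub
orders, and for every vertex $v$ a set $S(v)$ of $\Oof(d^2\log^7n)$ of their
hubs, such that every path in $\mathcal P$, say from $u$ to $v$, meets a hub in
$S(u)\cap S(v)$. Every hub is a concatenation of at most $J$ members of $\QQQ$.
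\end{lemma}
\begin{proof}
Start with empty sets $S(v)$. Call a path of $\mathcal P$ \emph{unserved} if it
does not yet have the required hub. Let $w(v)$ be the number of unserved paths
starting in $v$ plus the number ending in $v$. Apply Theorem~\ref{thm:hubs}, and
let $\kappa$ be the resulting weighted average of $|\WR[v]|$. As
$|\QQQ|\leq n^5$, we have $\kappa=\Oof(d^2\log^6n)$. For every $v$ with
$|\WR[v]|\leq4\kappa$, add $\WR[v]$ to $S(v)$.

The average of $|\WR[u]|+|\WR[v]|$ over the unserved paths, with ends $u$ and
$v$, is $2\kappa$. So for at least half of them this sum is at most $4\kappa$.
Each such path $P$ is now served by $\first(P)$. Thus $\Oof(\log n)$ repetitions
suffice.
\end{proof}

The information stored for each hub is as in Thorup's scheme for planar
digraphs~\cite{thorup}.

\begin{theorem}\label{thm:labels}
In polynomial time we can compute reachability labels of $\Oof(d^2\log^8n)$ bits
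for any digraph. For $0<\varepsilon\leq1$, we can likewise compute
$(1+\varepsilon)$-distance labels of
$\Oof(\varepsilon^{-1}d^2\log^8n\cdot\log^2(n\Delta))$ bits. Queries take time
polynomial in the label length.
\end{theorem}
\begin{proof}
For reachability, apply Lemma~\ref{lem:cover} to one path for every pair $(u,v)$
such that $u$ reaches $v$. For each $H\in S(v)$, the label of $v$ stores an
identifier of $H$, the first position on $H$ that $v$ reaches, and the last
position on $H$ that reaches $v$, as far as these exist. This takes
$\Oof(\log n)$ bits per hub. Now $u$ reaches $v$ if, and only if, on some hub in
$S(u)\cap S(v)$ the first position reached from $u$ is not later than the last
position reaching $v$.

For distances, the label of $v$ stores the name of $v$, which handles queries
with $u=v$. It also has one part for each power of two $D$ with
$1\leq D\leq2n\Delta$. To construct this part, apply Lemma~\ref{lem:cover} to
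one shortest path for every pair at distance in $(D/2,D]$. All hubs then have
length at most $JD$. For a vertex $y$ on a hub $H$, let $\pos(y)$ be the length
of $H$ up to $y$. Put $\delta=\varepsilon D/4$.

For $H\in S(v)$, scan the vertices $y$ of $H$ with $\dist(v,y)\leq D$ in their
order on $H$. Record the first of them. After that, record $y$ whenever
$\dist(v,y)-\pos(y)$ is smaller by more than $\delta$ than at the last recorded
vertex. This difference lies in $[-JD,D]$, so $\Oof(J/\varepsilon)$ vertices are
recorded. For each of them, store $\pos(y)$ and $\dist(v,y)$. For every $z$ on
$H$ with $\dist(v,z)\leq D$, there is a recorded $y$, not later than $z$, with
\[\dist(v,y)+\pos(z)-\pos(y)\leq\dist(v,z)+\delta.\]
Symmetrically, scanning $H$ backwards, we store $\Oof(J/\varepsilon)$ pairs
$(\pos(y'),\dist(y',v))$. For every $z$ on $H$ with $\dist(z,v)\leq D$, one of
them has $y'$ not earlier than $z$ and
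\[\pos(y')-\pos(z)+\dist(y',v)\leq\dist(z,v)+\delta.\]

On a query $(u,v)$, return the minimum of
$\dist(u,y)+\pos(y')-\pos(y)+\dist(y',v)$ over all $D$, all common hubs, and all
stored $y,y'$ with $\pos(y)\leq\pos(y')$. Every such value is the length of a
walk from $u$ to $v$. If $\dist(u,v)\in(D/2,D]$, the chosen shortest path meets
a common hub in some vertex $z$. Adding the two displayed inequalities shows
that the answer is at most
$\dist(u,v)+2\delta\leq(1+\varepsilon)\dist(u,v)$. Finally, a label has
$\Oof(\log(n\Delta))$ parts, each part has $\Oof(d^2\log^7n)$ hubs, and each hub
has $\Oof(\varepsilon^{-1}\log n)$ entries of $\Oof(\log(n\Delta))$ bits.
\end{proof}

\subsection{A characterization}

\begin{theorem}\label{thm:char}
Let $\CCC$ be a class of digraphs closed under taking subgraphs. Let $d(n)$ be
the maximum of $\nabla_\infty(G)$ over its $n$-vertex members, and let $\ell(n)$
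be the least length of reachability labels for $\CCC$. Then
\[d(n)/4\;\leq\;\ell(n)\;\leq\;\Oof\bigl((1+d(n))^2\log^8n\bigr).\]
Moreover, the following are equivalent.
\begin{enumerate}
\item The directed minors of the $n$-vertex members of $\CCC$ have density
$\log^{\Oof(1)}n$.
\item For every $n$-vertex member of $\CCC$, every path system of size at most
$n^5$ in it, and every weighting of its vertices, there is a hub order for which
the weighted average of $|\WR[v]|$ is $\log^{\Oof(1)}n$.
\item $\CCC$ has reachability labels of length $\log^{\Oof(1)}n$.
\item For every fixed $\varepsilon>0$ and polynomially bounded $\Delta$, the
class $\CCC$ has $(1+\varepsilon)$-distance labels of length $\log^{\Oof(1)}n$.
\end{enumerate}
The same holds with $n^{o(1)}$ in place of $\log^{\Oof(1)}n$ throughout.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{thm:labels}. For the lower bound, take an
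$n$-vertex digraph $G\in\CCC$ with $\nabla_\infty(G)=d(n)$. By
Lemma~\ref{lem:split}, it has a split model with $m\geq d(n)(p+q)/4$ linked
pairs. Select one arc from $X_i$ to $Y_j$ for each linked pair $(i,j)$. For a
set $F$ of linked pairs, let $G_F$ be the spanning subgraph that contains the
arcs inside the sets of the model and the selected arcs of the pairs in $F$.
Then $G_F\in\CCC$, and the root of $X_i$ reaches the root of $Y_j$ in $G_F$
exactly if $(i,j)\in F$. So the labels of the $p+q$ roots determine $F$. There
are $2^m$ choices of $F$, hence $\ell(n)(p+q)\geq m$.

Statement~1 implies Statement~2 by Theorem~\ref{thm:hubs}, and it implies
Statement~4 by Theorem~\ref{thm:labels}. The construction of reachability labels
uses only the hub orders in Statement~2, so Statement~2 implies Statement~3.
Distance labels decide reachability, so Statement~4 implies Statement~3.
Finally, Statement~3 implies Statement~1 by the lower bound.
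\end{proof}

\section{Steiner forests}\label{sec:forest}

We finish by combining Theorem~\ref{thm:hubs} with Lemma~\ref{lem:round}.
Following an idea of Chekuri and Jain~\cite{cj}, we group the pairs by a path
through which they are routed, and reduce each group to rooted problems. Our
hubs allow this to be done for a fractional solution.

\begin{theorem}\label{thm:dsf}
There is a deterministic polynomial-time algorithm which, given a feasible
instance of \Dsf{} on a digraph $G$, returns a solution of cost at most
$\Oof(d^6\log^{18}n)$ times the optimum of the flow relaxation, where
$d=\max\{1,\nabla_\infty(G)\}$.
\end{theorem}
\begin{proof}
Let $x$ be an optimal fractional solution with path distributions $\varphi_i$,
and let $z=c(x)$. As before we may assume $z>0$. Since $k\leq n^2$, it suffices
to connect half of the pairs at cost $\Oof(d^6\log^{17}n)\cdot z$, and then to
repeat on the remaining pairs.

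If the support of $\varphi_i$ contains a path of cost at most $z/k$, buy such a
path. This costs at most $z$ in total. Let $L=\lceil\log(2k)\rceil$. For every
other $i$, a random path from $\varphi_i$ has cost in $(z/k,2z]$ with
probability at least $1/2$. So for one of the $L$ values $D=2z,z,z/2,\dots$, it
has cost in $(D/2,D]$ with probability at least $1/(2L)$. Assign $i$ to one such
$D$, and call the paths of $\varphi_i$ with cost in this range \emph{relevant}.
Fix $D$, and let $I\neq\emptyset$ be the set of indices assigned to it. We
connect half of these pairs at cost $\Oof(d^6\log^{16}n)\cdot z$, which is
enough.

Let $\QQQ$ be the smallest path system that contains the relevant paths of all
$i\in I$. It has polynomial size. Apply Theorem~\ref{thm:hubs} with
\[w(v)=\frac1z\sum_{e\text{ leaves }v}c_ex_e+\frac{|\{i\in I:s_i=v\}|}{|I|}.\]
The total weight is $2$. Let $\kappa=\Oof(d^2\log^6n)$ be the resulting weighted
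average of $|\WR[v]|$. For a hub $H$, let $x^H_e=x_e$ if $H$ is weakly reachable
from the tail of $e$, and let $x^H_e=0$ otherwise. The first summand of $w$
gives
\begin{equation}\label{eq:sum}
\sum_Hc(x^H)\leq2\kappa z.
\end{equation}
The second summand shows that $|\WR[s_i]|\leq4\kappa$ for at least half of the
indices $i\in I$. For each such $i$, choose a hub $H(i)$ such that the relevant
paths $Q$ of $i$ with $\first(Q)=H(i)$ have total probability at least
$\eta=1/(8L\kappa)$. Call these paths \emph{selected}. On all their arcs,
$x^{H(i)}$ agrees with $x$.

Fix a hub $H$ that was chosen for some index. Selected paths cost more than
$D/2$, so $c(x^H)\geq\eta D/2$. Hence $H$ itself costs at most
$JD\leq2Jc(x^H)/\eta$, and we buy it.

Consider an index $i$ with $H(i)=H$. On every selected path of $i$, mark one
vertex of $H$. Let $m_i$ be a weighted median of the positions of these marks on
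$H$. Then the selected paths marked at or after $m_i$ have probability at least
$\eta/2$, and so do those marked at or before $m_i$. Take the former, keep their
parts from the mark to $t_i$, and normalize their probabilities. The resulting
distribution fits into $(2/\eta)x^H$.

Apply Lemma~\ref{lem:round} to these distributions for all $i$ with $H(i)=H$,
using the vertices of $H$ in their order as roots. We obtain an arc set of cost
$\Oof(d^2\log^3n)\cdot c(x^H)/\eta$ in which each such $t_i$ is reached from a
position of $H$ at or after $m_i$. Now reverse all arcs and the order of the
roots, and argue in the same way with the paths marked at or before $m_i$. This
gives an arc set with the same cost bound in which each such $s_i$ reaches a
position at or before $m_i$. Together with $H$, the two sets connect $s_i$ to
$t_i$.

By~\eqref{eq:sum}, the total cost over all hubs is
\[\Oof(d^2\log^3n)\cdot\frac{\kappa z}\eta
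=\Oof(d^2\log^3n\cdot L\kappa^2)\cdot z=\Oof(d^6\log^{16}n)\cdot z.\qedhere\]
\end{proof}

\end{document}
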